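\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Der}{Der}
\def\N{\mathbb N}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\C{\mathbb C}\def\A{\mathbb A}\def\G{\mathbb G_m}
\def\m{\mathfrak m}\def\fb{\mathfrak b}\def\cO{\mathcal O}\def\cZ{\mathcal Z}
\def\reg{\mathrm{reg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
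\numberwithin{equation}{section}

\begin{document}

\title{Minimal log discrepancies under small perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a complex log canonical pair $(X,\Delta)$ and a real number $q>0$. We prove that there is an integer $N$ such that the minimal log discrepancy of $(X,\Delta,I^q)$ at a point $x$ depends only on $I$ modulo $\m_x^N$, for every ideal $I$. This establishes Musta\c t\u a's ideal-adic semicontinuity conjecture, in its uniform form, in every dimension and with no further restriction on the singularities of $X$. We also obtain the Musta\c t\u a--Nakamura boundedness conjecture and the ascending chain condition for minimal log discrepancies on any fixed variety.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the extent to which a finite jet of an ideal determines its singularities. Given ideals $I,J$ of a local ring $(R,\m)$, we write $I\equiv J\bmod\m^N$ if $I+\m^N=J+\m^N$. Samuel \cite{Sam} and Hironaka \cite{Hir} proved that, under suitable hypotheses, small perturbations of this kind do not change an isolated singularity. For general ideals one can only hope to preserve individual invariants. This was achieved for Hilbert functions of filter-regular sequences by Ma, Quy and Smirnov \cite{MQS}, and for finitely many Betti numbers by Duarte \cite{Dua}, provided that the Hilbert function does not change. De Stefani and Smirnov \cite{DS} studied the same problem for $F$-singularities.

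We consider the minimal log discrepancy, the invariant which defines the classes of singularities in the minimal model program. Koll\'ar \cite{Kol} and de Fernex, Ein and Musta\c t\u a \cite{dFEM} showed that log canonicity survives small perturbations. Musta\c t\u a conjectured that the minimal log discrepancy itself is unchanged, with no hypothesis on the perturbation (see \cite{Ka1}). Kawakita proved this for purely log terminal pairs \cite{Ka1} and for surfaces \cite{Ka2}. On a fixed klt germ, the uniform version of the conjecture is equivalent both to a boundedness conjecture of Musta\c t\u a and Nakamura \cite{MN} and to Shokurov's ascending chain condition (ACC) on that germ \cite[Theorem 4.6]{Ka3}. The boundedness is known for surfaces and for monomial ideals \cite{MN}, and for smooth threefolds \cite{Ka4}; see also \cite{HLL} for terminal threefolds and \cite{CL} for generalized pairs. We prove these conjectures in general.

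\begin{main}
Let $(X,\Delta)$ be a log canonical pair over $\C$ and let $q=(q_1,\ldots,q_e)$ be positive real numbers. There exists $N\in\N$, depending only on $(X,\Delta)$ and $q$, such that the following holds for every nonempty closed subset $Z\subsetneq X$, with ideal $I_Z$, and all nonzero ideals $I_1,\ldots,I_e$ on $X$.
\begin{enumerate}[(i)]
\item If $J_1,\ldots,J_e$ are nonzero ideals with $J_j\equiv I_j\bmod I_Z^N$ for all $j$, then
\[
\mld_Z(X,\Delta,I_1^{q_1}\cdots I_e^{q_e})=\mld_Z(X,\Delta,J_1^{q_1}\cdots J_e^{q_e}).
\]
\item This minimal log discrepancy is computed by a divisor $E$ over $X$ whose log discrepancy with respect to $(X,\Delta)$ is at most $N$.
\end{enumerate}
\end{main}

The ACC on $(X,\Delta)$, for exponents in any DCC set, follows in Corollary \ref{C-acc}. Our $N$ is not effective and depends on $X$. We therefore do not obtain Shokurov's conjecture when $X$ is allowed to vary.

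The proof has two parts. The first is a geometric statement of independent interest: \emph{after a reparametrization $t\mapsto t^N$, an arc on a klt variety which is not contained in the singular locus can be moved off that locus} (Theorem \ref{T-smoothing}). This lets us count dimensions of families of arcs as if the variety were smooth. The second part splits the coordinates of an arc into those that are determined to very high order and the rest. In the first directions the ideals can be truncated in bounded degree, which gives a problem of finite type. The other directions contribute only a small error (Theorem \ref{T-key}).

Several ideas come from earlier work. Log discrepancies are read from codimensions of sets of arcs as in \cite{EMY,ELM}, and the finite-dimensional models of Section \ref{S-prelim} follow the idea of Grinberg, Kazhdan and Drinfeld \cite{Dri}. Proposition \ref{P-mori} combines the many-point bend-and-break of Miyaoka and Mori \cite{MM} with a rescaling in the style of Brody's lemma. Li and Zhou \cite{LZ} used rational curves to bound minimal log discrepancies of isolated Fano cone singularities, and Denef \cite{Den} used toroidalization to lift arcs. Semicontinuity also plays a role in \cite{Ka4}. Landi \cite{Lan} recently proved Ambro's lower semicontinuity conjecture. Our Proposition \ref{P-lower} is a statement of a similar nature, for arcs lying over a prescribed arc of a base; we prove it without using \cite{Lan}.

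Section \ref{S-prelim} collects definitions and facts on approximation of holomorphic discs. Section \ref{S-smoothing} shows how to move arcs off the singular locus, and Section \ref{S-mld} proves the main result. Section \ref{S-appl} gives the application to the ACC and some examples.

\section{Preliminaries}\label{S-prelim}

Varieties are complex unless otherwise stated. We follow \cite{KM} for singularities of pairs, and boundaries are effective $\R$-divisors. A \emph{divisorial valuation} is a positive integer multiple $v$ of $\ord_E$, where $E$ is a prime divisor over $X$. Its log discrepancy is $A_{X,\Delta}(v)$, or $A_X(v)$ if $\Delta=0$. Writing $I^q=\prod I_j^{q_j}$, we set
\[
\mld_Z(X,\Delta,I^q)=\inf\Big\{A_{X,\Delta}(v)-\sum_jq_jv(I_j)\ \Big|\ v\text{ divisorial with centre in }Z\Big\}.
\]
This is either a nonnegative minimum or $-\infty$. A divisor with centre in $Z$ \emph{computes} it if it attains the minimum or, in the second case, gives a negative value.

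Let $E=\sum E_i$ be a simple normal crossings (snc) divisor on a smooth variety. The \emph{contact vector} of an arc $\theta$ not contained in $E$ is $\nu=(\ord_\theta E_i)_i$. We write $|\nu|=\sum\nu_i$. If $V$ is normal of dimension $n$ and $\pi\colon V\to\A^n$ is quasi-finite, $\Ram$ denotes the ramification divisor. When $K_V$ is $\Q$-Cartier so is $\Ram$, and $A_V(v)+v(\Ram)$ is the order along $v$ of $\pi^*(dy_1\wedge\dots\wedge dy_n)$ as a logarithmic form. In particular, this number is an integer.

\subsection{Approximations of discs}
A \emph{disc} in $V$ is a holomorphic map to $V$ from a neighbourhood of a closed disc in $\C$. Limits are uniform, and we change radii slightly when necessary. The total degree of a $\Q$-Cartier divisor on a disc whose boundary avoids it is the same for all nearby discs.

\begin{definition}
Let $V$ be a normal variety, and let $\gamma$ be a holomorphic map from a domain of $\C$ to $V$ whose image is not contained in $\Sing V$. We say that $\gamma$ is \emph{smoothable} if, on some neighbourhood of each point, it is a limit of holomorphic maps to $V_\reg$. The same term applies to holomorphic arcs, that is, to germs at $0$.
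\end{definition}

Smoothability is preserved by nonconstant reparametrizations. An integral $\Q$-Cartier divisor has integer order at every point of a smoothable disc not contained in it, because it is Cartier on $V_\reg$.

Let $V$ be normal of dimension $n$, let $\pi=(y_1,\ldots,y_n)\colon V\to\A^n$ be quasi-finite, and let $\gamma$ be a disc along whose boundary $\pi$ is \'etale. The normalization $\bar V$ of $\A^n$ in $\C(V)$ contains $V$ as an open subset. Choose a primitive element $z\in\cO(\bar V)$ which separates the points of the fibre through some boundary point of $\gamma$, and let $P(y,z)$ be its minimal polynomial. Then $P_z=\partial P/\partial z$ does not vanish identically on $\gamma$, the map $\pi$ is \'etale where $P_z\neq0$, and $P_z\cO(\bar V)\subseteq\C[y,z]$.

Embed $\bar V$ in an affine space with $y,z$ among the coordinates. Fix any polynomial $h=P_zh_1$ which does not vanish on the boundary of $\gamma$. Let $\phi$ be the monic polynomial with the same zeros as $h(\gamma)$, and let $\ell=\deg\phi$.

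\begin{lemma}\label{L-newton}
Let $\phi_k\to\phi$ be monic polynomials of degree $\ell$, and let $\xi_k\in\bar V(\C[t]/\phi_k^4)$ satisfy $\phi_k\mid h(\xi_k)$. Suppose that the representatives of the $\xi_k$ of degree $<4\ell$ converge to the remainder of $\gamma$ modulo $\phi^4$. Then for $k\gg0$ there are discs $\gamma_k\to\gamma$ in $V$ such that $\pi\gamma_k-\pi\gamma$ is polynomial of degree $<4\ell$, the function $h(\gamma_k)/\phi_k$ is a unit, and $\gamma_k\equiv\xi_k\bmod\phi_k^2$.
\end{lemma}

\begin{proof}
Adding to $\gamma$ a polynomial vector of degree $<4\ell$, which tends to $0$, we get a map $x=(y,z,\ldots)$ to the affine space with $x\equiv\xi_k\bmod\phi_k^4$. By Rouch\'e's theorem, $H=h(x)$ is $\phi_k$ times a unit. Hence $P(y,z)=H^4a$, and $a\to0$ by the maximum principle. For $z'=z+P_z(y,z)H^2w$, Taylor's formula turns $P(y,z')=0$ into
\[
h_1^2a+w+H^2w^2Q(x,w)=0,
\]
with $Q$ a polynomial. The contraction principle gives a holomorphic solution $w$ tending to $0$.

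Each coordinate satisfies a relation $P_zx_i=G_i(y,z)$ on $\bar V$, and this holds modulo $H^4$ along $x$. Since $P_z(y,z')=P_z(y,z)(1+O(H^2w))$, the function $G_i(y,z')/P_z(y,z')$ is holomorphic and congruent to $x_i$ modulo $H^2$. These functions define $\gamma_k$. Convergence holds on the boundary, hence everywhere, and Rouch\'e's theorem gives the assertion on $h(\gamma_k)$.
\end{proof}

Suppose that, on a fixed neighbourhood of each zero of $h(\gamma)$, we are given a sequence of maps to $V$ converging to $\gamma$. The zeros of $h$ along these maps define $\phi_k$, and their jets define $\xi_k$. The hypotheses of the lemma hold by Cauchy's formula for remainders. We say that the resulting $\gamma_k$ are obtained by \emph{patching}. They agree with the local maps modulo $h^2$, and $h$ has no other zeros along them.

\begin{remark}\label{R-closed}
By patching, a smoothable disc is a limit of discs in $V_\reg$. This applies in any normal affine variety, since there is a Noether normalization which is \'etale at a given smooth point. Consequently, \emph{a limit of smoothable discs is smoothable, unless it is contained in $\Sing V$}.
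\end{remark}

Now let $y_s$ be a holomorphic family of discs in $\C^n$, parametrized by a germ of a manifold $(S,0)$, with $y_0=\pi\gamma$. Near the boundary circle, $y_s$ has a unique lift to $V$ close to $\gamma$. The lift extends to a disc $\gamma_s$ exactly when the negative Laurent coefficients of its coordinates vanish. This defines an analytic subset $L\subseteq S$, the \emph{lifting locus}.

A \emph{chart of order $j$} for $\gamma_s$ at $p$ is a factorization $\gamma_s(t)=\Psi(t,u(t))$ near $p$, where $u$ is holomorphic with values in $\C^n$, $\Psi$ is holomorphic with values in $V$, and $\det(\partial(\pi\Psi)/\partial u)(t,u(t))$ has order $j$ at $p$. If $\gamma_s(p)\in V_\reg$, local coordinates give a chart of order $\ord_p\gamma_s^*\Ram$.

\begin{lemma}\label{L-charts}
Let $s\in L$. Suppose that $\gamma_s$ has a chart of order $j_p$ at each point $p$ where $\pi$ is not \'etale along $\gamma_s$. Then $L$ contains an analytic germ at $s$, of codimension at most $\sum j_p$ in $S$, whose discs factor through the same maps $\Psi$, with nearby $u$.
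\end{lemma}

\begin{proof}
Consider $u\mapsto\pi\Psi(t,u(t))$ on the Banach space of bounded holomorphic maps from a small disc around $p$ to $\C^n$. Its derivative is injective, with closed image of codimension $j_p$. So it is locally an embedding onto a submanifold of codimension $j_p$. Requiring the members of the family to lie on these submanifolds imposes $\sum j_p$ equations. The resulting local lifts agree with the unique lift over the rest of the disc.
\end{proof}

\begin{proposition}\label{P-dim}
Suppose that $K_V$ is $\Q$-Cartier and $\gamma$ is smoothable. Then $L$ contains an analytic germ at $0$, of codimension at most $\deg\gamma^*\Ram$ in $S$, all of whose discs are smoothable.
\end{proposition}

\begin{proof}
The assertion passes to submanifolds of $S$. We may therefore enlarge the family by adding to $y_s$ all polynomial vectors of degree $<4\ell$. Patching gives $s_k\to0$ in $L$ such that $\gamma_{s_k}$ lies in $V_\reg$. By Lemma \ref{L-charts}, $L$ has codimension at most $\deg\gamma^*\Ram$ at $s_k$. Hence some irreducible component of $(L,0)$ has at most this codimension and contains infinitely many $s_k$. The discs meeting $\Sing V$ form a proper analytic subset of this component, so all its discs are smoothable.
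\end{proof}

\begin{remark}\label{R-tangent}
Upper bounds for dimensions will come from the following observation. Let $Y\to V$ be a resolution, $E$ an snc divisor containing its exceptional locus, and $\gamma_s$ an irreducible analytic family of discs whose boundaries avoid the image of $E$. Near a general $s$, the lifts $\theta_s$ to $Y$ vary holomorphically, and they meet $E$ with constant contact vectors at holomorphically varying points $p(s)$. A local equation of $E_i$ thus pulls back to $(t-p(s))^{\nu_i}$ times a unit. It follows that, for a tangent vector $\partial$ to the family, the vector fields
\[
\partial\theta+(\partial p)\,\partial_t\theta\qquad\text{and}\qquad(t-p)\,\partial_t\theta
\]
are sections of $\theta^*T_Y(-\log E)$ near $p$.
\end{remark}

\section{Moving arcs off the singular locus}\label{S-smoothing}

Arcs in this section are holomorphic. We will prove the following statement by induction on $n$.

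\smallskip
\noindent$(\mathrm S_n)$ \emph{For every klt variety $V$ of dimension $n$ there is $N>0$ such that $\gamma(t^N)$ is smoothable for every arc $\gamma$ not contained in $\Sing V$.}
\smallskip

We begin with cones. Let $W=\Spec\bigoplus_{j\ge0}A_j$ be a normal variety of dimension $n$ with $\dim A_0\le n-2$. Assume that some $\omega_W^{[\iota]}$, $\iota>0$, is generated by a homogeneous element of degree $\iota a$, where $a>0$. Choose homogeneous generators $x_i$ of degrees $w_i\ge0$, and a common multiple $w$ of the positive $w_i$. The \emph{vertex} of $W$ is the fixed locus of $\G$.

\begin{proposition}\label{P-mori}
There is a constant $b$ such that, for general $p\in W$, there is a nonconstant smoothable polynomial map $R\colon\A^1\to W$ with $R(0)=p$, with $\deg x_i(R)\le b$ for all $i$, and with $x_i(R)$ constant when $w_i=0$.
\end{proposition}

\begin{proof}
Take $b=2nw/a$. Fix a finite map $W\to\A^n$ and $h=P_z$ as in Section \ref{S-prelim}. Let $M_\ell$ be the scheme of finite type parametrizing pairs $(\phi,\xi)$, where $\phi(u)$ is monic of degree $\ell$, $\xi$ is a map from the finite scheme $\{\phi^4=0\}$ to $W$, and $\phi\mid h(\xi)$. Let $M_\ell^\circ$ be the open subset where $\xi$ lands in $W_\reg$. A polynomial map $R$ with $h(R(0))\ne0$ defines a point $[R]\in M_\ell$, with $\phi$ the monic scalar multiple of $h(R)$. If $[R]$ lies in the closure of $M^\circ_\ell$, then $R$ is smoothable by Lemma \ref{L-newton}.

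Spread out all data over a finitely generated subring of $\C$, localized so that the hypotheses on $W$ hold in all geometric fibres. Consider the nonconstant $R$ which satisfy the required degree conditions, with $h(R(0))\neq0$ and $[R]\in\overline{M^\circ_\ell}$. They form a constructible set, and so do their values $R(0)$. It suffices to show that these values are dense in every closed fibre. We thus work over the algebraic closure $\Bbbk$ of a finite field. We fix a nonempty open set $W'\subseteq W_\reg\cap\{h\ne0\}$ disjoint from the vertex, and look for $R$ with $R(0)\in W'$.

\emph{Step 1: a large family of curves.} A general fibre of $\Proj\bigoplus A_j\to\Spec A_0$ has positive dimension, and the image of $\Sing W$ has codimension at least two in it. Choose a complete irreducible curve in such a fibre which avoids that image and meets the image of $W'$. On a suitable smooth finite cover $C$, of genus $g$, it is given by a line bundle $\mathcal L$ of positive degree and sections $x_i\in H^0(\mathcal L^{w_i})$. These form a section $\gamma$ of the associated bundle with fibre $W_\reg$, and the vertical tangent bundle has degree $a\deg\mathcal L$ along $\gamma$. Composing with Frobenius, we make $\deg\mathcal L$ arbitrarily large while keeping $g$ fixed.

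Let $k=\lceil a\deg\mathcal L/2n\rceil$. Choose distinct $c_1,\ldots,c_k\in C$ such that the orbits $O_j=\G\cdot\gamma(c_j)$ meet $W'$. The sections of the bundle with fibre $W$ whose value at each $c_j$ lies in $\overline{O_j}$ form an affine cone, since their coordinates of degree zero are fixed constants. By the deformation estimate \cite[II.1.7]{RC}, this cone has a component $\mathcal T$ through $\gamma$ with
\[
\dim\mathcal T\ge a\deg\mathcal L+n(1-g)-k(n-1)\ge k+1.
\]
Passing through the vertex at $c_j$ is a single homogeneous equation on $\mathcal T$. So some $\gamma_0\in\mathcal T$ passes through the vertex at every $c_j$ without being contained in the vertex. One of the sections $f_i=x_i^{w/w_i}$, $w_i>0$, is nonzero along $\gamma_0$. At some $c=c_j$ it vanishes to order at most $w\deg\mathcal L/k\le b$.

\emph{Step 2: rescaling.} Choose $\Spec\Bbbk[[\lambda]]\to\mathcal T$ with closed point $\gamma_0$, whose generic point is a section in $W_\reg$ with value in $O_j$ at $c$. In a parameter $t$ at $c$ it is given by series $x_i\in\Bbbk[[\lambda]][[t]]$. We view them as bounded functions on the open unit disc over the algebraic closure $K$ of $\Bbbk((\lambda))$. By Weierstrass preparation, a general $\Bbbk$-linear combination of the $f_i$ has at most $b$ zeros there.

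Act by an element $\mu\in\G(K)$ so that the value at $t=0$ becomes a $\Bbbk$-point $p\in O_j\cap W'$. Since $\gamma_0(c)$ is in the vertex, $|\mu|>1$. Since $\gamma_0$ is not contained in the vertex, the new series $x_i=\sum_la_{il}t^l$ have a coefficient of absolute value greater than $1$. Their coefficients are bounded, so there is $\rho\in K$ with $|\rho|<1$ and $\max_{i,\,l\ge1}|a_{il}\rho^l|=1$.

The reduction $R(u)$ of $x(\rho u)$ is a nonconstant polynomial map with $R(0)=p$. The bound on zeros gives $\deg f_i(R)\le b$, hence $\deg x_i(R)\le b$. Finally, $x(\rho u)$ and the Weierstrass polynomial of $h(x(\rho u))$ define a point of $M_\ell$ over the valuation ring of $K$. Its generic point is in $M_\ell^\circ$ and its closed point is $[R]$.
\end{proof}

A \emph{curve of degree $d$ with leading term $p$} is a polynomial map $R\colon\A^1\to W$ such that $u^{-d}\cdot R(u)\to p$ as $u\to\infty$. Suppose that $\pi=(y_1,\ldots,y_n)\colon W\to\A^n$ is quasi-finite, with $y_i$ homogeneous of degree $k_i$. Then $\iota\Ram$ is the divisor of a homogeneous function of degree $\iota(\sum k_i-a)$. If $\pi$ is \'etale at $p$, it follows that
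\begin{equation}\label{E-ram}
\deg R^*\Ram=d\Big(\sum k_i-a\Big).
\end{equation}

\begin{lemma}\label{L-free}
Suppose that $W$ is klt, and fix $d>0$. For general $p$, the curves of degree $d$ with leading term $p$ on which $\Ram$ has integer order at every point form a family of dimension at most $da$.
\end{lemma}

\begin{proof}
As $p$ varies in the \'etale locus of $\pi$, these curves form a constructible set. Let $\mathcal Q$ be a smooth irreducible stratum whose leading terms are dense in $W$. We must show that $\dim\mathcal Q\le da+n$.

Take a log resolution $(Y,E)$ of $(W,\Ram)$ and a general $R\in\mathcal Q$, with lift $\theta$. Let $\mathcal E\subseteq\bigoplus\cO_{\mathbb P^1}(dk_i)$ be the subsheaf which is the whole sheaf near $\infty$ and, on $\A^1$, is generated by the images under $d\pi$ of $\theta^*T_Y(-\log E)$ and $\partial_u\theta$. By Remark \ref{R-tangent}, $T_R\mathcal Q$ embeds in $H^0(\mathcal E)$.

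At a point $u$ with contact vector $\nu\neq0$, the image of $\theta^*T_Y(-\log E)$ has colength $\sum\nu_iA_W(E_i)+\ord_uR^*\Ram$. The first summand is positive and the second is an integer, so the first is at least $1$. Adding $\partial_u\theta$ lowers the colength by at most $1$. Thus $\mathcal E$ has colength at least $\ord_uR^*\Ram$ at $u$, and \eqref{E-ram} gives $\deg\mathcal E\le da$.

By generic smoothness of $\mathcal Q\to W$, the sections of $\mathcal E$ generate its fibre at $\infty$. So $\mathcal E$ is a sum of line bundles of nonnegative degree, and $h^0(\mathcal E)=\deg\mathcal E+n\le da+n$.
\end{proof}

We next transfer these curves from a cone to a singularity which degenerates to it. An arc of contact order $d$ with a prime divisor is called \emph{general} if its closed point, together with the leading coefficient of a local equation of the divisor, lies outside a certain proper closed subset.

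\begin{proposition}\label{P-plt}
Assume $(\mathrm S_{n-1})$. Let $Z$ be klt of dimension $n$, and let $Z'\to Z$ be a projective birational morphism with a single exceptional divisor $F$, such that $(Z',F)$ is plt and $-F$ is relatively ample. For every sufficiently divisible $d$, general arcs of contact order $d$ with $F$ are smoothable in $Z$.
\end{proposition}

\begin{proof}
We may replace $Z$ by any affine neighbourhood of the generic point of the centre of $F$. Put $\mathfrak a_j=\{g\mid\ord_Fg\ge j\}$ and
\[
\cZ=\Spec\bigoplus_{j\in\Z}\mathfrak a_j\eta^{-j},\qquad W=\{\eta=0\}=\Spec\bigoplus_{j\geq0}\mathfrak a_j/\mathfrak a_{j+1},
\]
where $\eta$ has degree $-1$. Then $\cZ$ is a normal variety and $\cZ\smallsetminus W=Z\times\G$. The variety $W$ is the orbifold cone over the log Fano pair $(F,\mathrm{Diff}_F(0))$, and it is normal and klt. This is the standard degeneration attached to a plt blow-up, see \cite[\S2.4]{LX}. (If the centre is not a point, apply this to the geometric generic fibre of a map from $Z$ to an affine space which is dominant and generically finite on the centre, and shrink $Z$.)

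Let $a=A_Z(F)>0$ and let $\omega$ generate $\omega_Z^{[\iota]}$. Then $\eta^{-\iota a}\omega\wedge(d\eta)^{\iota}$ generates $\omega_{\cZ}^{[\iota]}$, and it induces a generator of $\omega_W^{[\iota]}$ of degree $\iota a$. So $W$ is a cone of the type considered above. After shrinking $Z$, graded Noether normalization gives $y_i\in\mathfrak a_{k_i}$ whose initial forms define a quasi-finite map $\pi\colon W\to\A^n$. The map
\[
\tilde\pi=(\eta^{-k_1}y_1,\ldots,\eta^{-k_n}y_n,\eta)\colon\cZ\to\A^{n+1}
\]
is quasi-finite near $W$, and its ramification divisor restricts to that of $\pi$.

\emph{Step 1: for sufficiently divisible $d$ and general $p\in W$, there is a smoothable curve $R$ of degree $d$ with leading term $p$.} Let $R_0$ be given by Proposition \ref{P-mori}, and let $d_0=\max_{w_i>0}(w/w_i)\deg x_i(R_0)$. This is a bounded positive integer, and $R_1(u)=u^{d_0}\cdot R_0(u^{-w})$ is a curve of degree $d_0$ with leading term $p$. It is smoothable away from $0$, and $R_1(0)$ is not in the vertex.

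The complement of the vertex is covered by the \'etale maps $\G\times\{x_i=1\}\to W$, $w_i>0$. The slices $\{x_i=1\}$ are therefore klt of dimension $n-1$. By $(\mathrm S_{n-1})$ there is $N_1$, depending only on $W$, such that $R_1(u^{N_1})$ is smoothable at $0$ as well. If $d$ is divisible by all possible values of $N_1d_0$, take $R(u)=R_1(u^{d/d_0})$.

\emph{Step 2: deforming $R$ out of $W$.} Let $\gamma$ be a general arc of contact order $d$ with $F$. Setting $\eta=t^d$ lifts it to an arc $\hat\gamma$ in $\cZ$, and $p=\hat\gamma(0)$ is a general point of $W$. In particular, $\tilde\pi$ has a local inverse $\psi$ with $\psi(\tilde\pi(p))=p$. On a large disc $|u|\le\rho$, consider the following maps $(Y_1,\ldots,Y_n,\eta)$ to $\C^{n+1}$:
\[
Y_i(u)=\epsilon^{-dk_i}y_i(\gamma(\epsilon u))+\sum_{0\le j<dk_i}\beta_{ij}u^j,\qquad\eta=\epsilon^d.
\]
They depend holomorphically on the $1+d\sum k_i$ parameters $(\epsilon,\beta)$, and give $\tilde\pi R$ at a point $(0,\beta^0)$. As $W_\reg\subseteq\cZ_\reg$, the curve $R$ is smoothable in $\cZ$. By Proposition \ref{P-dim} and \eqref{E-ram}, there is a germ $\mathcal N$ at $(0,\beta^0)$, of dimension at least $da+1$, whose members lift to smoothable discs in $\cZ$.

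Let $\rho_0$ be small. On the region $|u|\ge\rho$, $|\epsilon u|\le\rho_0$, the point $\big((u^{-dk_i}Y_i(u))_i,(\epsilon u)^d\big)$ stays close to $\tilde\pi(p)$. The lifts therefore extend over this region, with values in $\cZ_\reg$, by the formula
\begin{equation}\label{E-annulus}
u\longmapsto u^d\cdot\psi\big((u^{-dk_i}Y_i(u))_i,(\epsilon u)^d\big).
\end{equation}
For $\epsilon=0$ we obtain curves in $W$ of degree $d$ with leading term $p$. Since they are smoothable in $\cZ$, the divisor $\Ram$ has integer orders on them. By Lemma \ref{L-free}, $\mathcal N$ is not contained in $\{\epsilon=0\}$.

A member of $\mathcal N$ with $\epsilon\ne0$ gives, in the variable $t=\epsilon u$, a smoothable disc in $Z$ defined on $|t|\le\rho_0$. By \eqref{E-annulus}, these discs converge to $\gamma$ on $|t|=\rho_0$ as $\epsilon\to0$. Since $Z$ is affine, they converge on the whole disc, and Remark \ref{R-closed} concludes the proof.
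\end{proof}

\begin{theorem}\label{T-smoothing}
Let $V$ be a klt variety of dimension $n$, and let $Y\to V$ be a projective resolution whose exceptional divisors form an snc divisor $E$. There is $N>0$ with the following property. If an arc in $Y$ is contained neither in $E$ nor in the preimage of $\Sing V$, and its contact vector is divisible by $N$, then its image in $V$ is smoothable. In particular, $(\mathrm S_n)$ holds.
\end{theorem}

\begin{proof}
The last assertion follows by taking a resolution which is an isomorphism over $V_\reg$. The theorem is clear for $n\le1$, so we assume $(\mathrm S_{n-1})$. We may also assume that $V$ is affine. Call an arc in $Y$ \emph{good} if its image in $V$ is smoothable. All arcs below are assumed not to be contained in $E$ or in the preimage of $\Sing V$. Arcs disjoint from $E$ are good, as a general translation in local coordinates moves them off any subset of codimension two.

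Over $V$, the divisor $K_Y+E$ is $\Q$-linearly equivalent to $\sum A_V(E_i)E_i$, whose coefficients are positive. By \cite[Theorem 1.8]{Bir}, a $(K_Y+E)$-MMP over $V$ with ample scaling terminates and contracts all the $E_i$. Number them in the order of contraction. We construct, by descending induction on $i$, integers $N_i$ such that every arc meeting only $E_i$, with contact order divisible by $N_i$, is good.

Let $Z_0'\to Z_0$ be the step which contracts $E_i$, and put $\Gamma=\sum_{l>i}(1-1/N_l)E_l$ on both varieties. They are $\Q$-factorial, and they are dlt with the reduced transform of $E$ as boundary. Hence $(Z_0,\Gamma)$ is klt and $(Z_0',E_i+\Gamma)$ is plt. Moreover, $-E_i$ is ample over $Z_0$.

Near the generic point of the centre of $E_i$ on $Z_0$, write $m_lE_l=\operatorname{div}(g_l)$ for $l>i$. Let $Z$ and $Z'$ be the normalizations of $Z_0$ and $Z'_0$ in the field obtained by adjoining the $g_l^{1/m_lN_l}$. In codimension one, $Z\to Z_0$ ramifies only along the $E_l$, with index $N_l$. By \cite[Proposition 5.20]{KM}, $Z$ is klt and $(Z',F)$ is plt, where $F$ is the reduced preimage of $E_i$. The components of $F$ are therefore disjoint. So are their images, as $Z'\to Z$ has connected fibres and exceptional locus $F$. Shrinking $Z$, we may assume that $F$ is prime.

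If $N_i$ is sufficiently divisible, a general arc whose contact order with $E_i$ is a multiple of $N_i$ lifts to an arc to which Proposition \ref{P-plt} applies. The lift is thus a limit of discs in $Z_\reg$. The image in $V$ of each of these discs is smoothable. Indeed, $Z_0\dashrightarrow Y$ is an open immersion outside codimension two. After a small translation, any germ of the disc therefore maps to $Y$ and meets at most one component $E_l$ of $E$, with $l>i$ and with contact order divisible by $N_l$. The translated germ is good by induction, and Remark \ref{R-closed} applies. The same remark now shows that the general arcs under consideration are good, and then that all of them are.

Let $N$ be a common multiple of the $N_i$. In local coordinates, an arc as in the statement has $z_i=t^{\nu_i}u_i(t)$, where $z_i$ defines $E_i$, $u_i$ is a unit and $N\mid\nu_i$. Replace $t^{\nu_i}$ by $(t-t_i)^{\nu_i}$, with distinct small $t_i$. The resulting discs are good at every point, hence so is their limit.
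\end{proof}

\section{Minimal log discrepancies under small perturbations}\label{S-mld}

From now on arcs are formal, unless they are called holomorphic. Let $\kappa\subset\C$ be a countable algebraically closed field. For $x\in\C[[t]]^s$ put
\[
T_\kappa(x)=\{\delta x\mid\delta\in\Der_\kappa(\C)\},\qquad c_\kappa(x)=\dim_\C\C[[t]]^s/T_\kappa(x),
\]
where derivations act on coefficients. The number $c_\kappa(x)$ is the codimension, in the space of arcs, of the Zariski closure of $x$ over $\kappa$. If it is finite, then $x$ satisfies no nonzero polynomial equation over $\kappa((t))$, as one sees by differentiating an equation of least degree.

Let $y\in\C[[t]]^r$, and let $\kappa'$ be the algebraic closure of the field generated over $\kappa$ by its coefficients. Then
\begin{equation}\label{E-add}
T_\kappa(y,x)\cap(0\oplus\C[[t]]^s)=T_{\kappa'}(x),\qquad c_\kappa(y,x)=c_\kappa(y)+c_{\kappa'}(x).
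\end{equation}

We will use weak toroidalization \cite[Theorem 1.1]{ADK}. It states that a dominant morphism of varieties over a field of characteristic zero becomes, after projective birational modifications of source and target, a toroidal morphism $f\colon(Y,E)\to(B,D)$ of smooth varieties with snc divisors. One can require that $E$ contain the preimage of a given proper closed subset, and that $Y\smallsetminus E$ embed as an open subset in the original source. For such a morphism $f^{-1}(D)\subseteq E$, each $E_i$ either dominates $B$ or maps into $D$, and
\[
\Omega=\Omega_Y(\log E)/f^*\Omega_B(\log D)
\]
is locally free of rank $s=\dim Y-\dim B$.

Suppose that $x\colon Y\to\A^s$ is a morphism such that $(x,f)$ is \'etale outside $E$. The section $dx_1\wedge\dots\wedge dx_s$ of $\det\Omega$ then has divisor $\sum\alpha_iE_i$. For an arc $\theta$ with contact vector $\nu$, the image $\Lambda_\theta\subseteq\C[[t]]^s$ of $\theta^*\Omega^\vee$ under $dx$ is a submodule of colength $\alpha\cdot\nu$.

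\begin{lemma}\label{L-generic}
Suppose that these data are defined over $\kappa$, and let $\sigma\in B(\kappa[[t]])$ not be contained in $D$.
\begin{enumerate}[(i)]
\item If $\theta$ is an arc over $\sigma$ not contained in $E$, then $T_\kappa(x\theta)\subseteq\Lambda_\theta$.
\item Let $\nu$ be the contact vector of an arc lying over some $\tilde\sigma\equiv\sigma\bmod t^M$, where $M>\ord_\sigma D$. Then there is an arc $\theta$ over $\sigma$ with contact vector $\nu$ and $T_\kappa(x\theta)=\Lambda_\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A derivation $\delta$ kills $\sigma$, and $\delta u/u\in\C[[t]]$ for every nonzero $u\in\C[[t]]$. It thus defines a section of $\theta^*\Omega^\vee$.

(ii) Work in a chart around the closed point of the given arc, where the components $E_i$ with $\nu_i>0$ have equations $z_i$ and the others are absent. Adjoining $t$ and units $u_i$ with $z_i=t^{\nu_i}u_i$ gives a smooth $\kappa[t]$-scheme $Y^\nu$, whose relative cotangent sheaf is the pullback of $\Omega_Y(\log E)$. Define $B^\mu$ in the same way from the contact vector $\mu$ of $\sigma$. The induced map $Y^\nu\to B^\mu$ is smooth, with relative cotangent sheaf the pullback of $\Omega$.

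The lifts of $\sigma$ and $\tilde\sigma$ to $B^\mu$ have the same closed point. So the fibre over $\sigma$ is a smooth $\kappa[[t]]$-scheme with nonempty special fibre. Choose a $\C[[t]]$-section whose $s$ \'etale coordinates have coefficients algebraically independent over $\kappa$. Derivations take arbitrary values on these coefficients, which gives the equality.
\end{proof}

Let $X$ be an affine variety of dimension $n$ with canonical singularities, and let $\pi\colon X\to\A^n$ be finite. Both are defined over a countable algebraically closed field $\kappa_0$, and we take $\kappa\supseteq\kappa_0$.

\begin{remark}\label{R-valuations}
Apply Lemma \ref{L-generic}, with $B$ a point, to a log resolution of $\Ram$ and of finitely many nonzero ideals $I_j$ defined over $\kappa$. If $c_\kappa(\pi\gamma)<\infty$, the contact vector of $\gamma$ defines a monomial valuation $v$, divisorial or trivial, with
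\[
v(I_j)=\ord_\gamma I_j,\qquad A_X(v)\le c_\kappa(\pi\gamma)-\ord_\gamma\Ram.
\]
Conversely, given a divisorial $v$ defined over $\kappa$, there is $\gamma$ for which these relations hold with equality and $T_\kappa(\pi\gamma)$ is a $\C[[t]]$-module. On an affine space we have $v(g)\le\deg(g)A(v)$ for every nonzero polynomial $g$. Hence, if $g$ is defined over $\kappa$,
\begin{equation}\label{E-izumi}
\ord_t g(y)\le\deg(g)\,c_\kappa(y).
\end{equation}
\end{remark}

Split the coordinates as $\pi=(y,x)\colon X\to\A^r\times\A^s$. Let $B\to\A^r$ be a dominant morphism from a smooth variety, and let $g(y)$ be a nonzero polynomial such that this morphism is smooth where $g\ne0$. Let $V$ be the normalization of a component of $X\times_{\A^r}B$ which dominates $\A^s\times B$. Suppose that $Y\to V$ is projective and birational, that $f\colon(Y,E)\to(B,D)$ and $x$ are as above, and that the divisor $\Ram$ of $X$ pulls back to $\sum\varrho_iE_i$. Put $\lambda_i=\alpha_i-\varrho_i$.

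Where $g\ne0$, the variety $V$ is smooth over $X$. There it is canonical, and the pullback of $\Ram$ is the ramification divisor of $V\to\A^s\times B$. In particular,
\begin{equation}\label{E-horizontal}
\lambda_i=A_V(E_i)\ge1\quad\text{if $E_i$ dominates $B$.}
\end{equation}
The next proposition is the only place where Theorem \ref{T-smoothing} is used.

\begin{proposition}\label{P-lower}
Fix finitely many nonzero ideals $\fb_j$ on $V$. There is $N>0$ with the following property. Let $\theta$ be a holomorphic arc in $Y$ with contact vector $\nu\ne0$. Let $\nu'\le\nu$ be a vector of natural numbers with the same support, such that $\nu'\equiv\nu\bmod N$, and $\nu_i'=\nu_i$ whenever $g$ vanishes on $E_i$. Then there is an arc $\theta''$ over $\sigma=f\theta$, with contact vector $\nu''$, such that
\[
\lambda\cdot\nu''\le\lambda\cdot\nu'\qquad\text{and}\qquad\ord_{\theta''}\fb_j\ge\sum_i\nu_i'\ord_{E_i}\fb_j\quad\text{for all }j.
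\]
\end{proposition}

\begin{proof}
Take $N$ from Theorem \ref{T-smoothing}, applied to $Y\to V$ over $\{g\ne0\}$. Shrink $B$ around $\sigma(0)$ so that it has \'etale coordinates $b_l$ which include equations of the components of $D$. We apply Section \ref{S-prelim} to the quasi-finite map $(x,b)$ on $V$ and to the image $\gamma$ of $\theta$.

Choose $h$ to vanish on the image of $E$, and to vanish to high order at $\gamma(0)$. Choose the disc so small that $h(\gamma)$ vanishes only at $0$, with order $\ell$. Let $S=S_x\times S_b$ be the space of perturbations of $(x\gamma,b\gamma)$ by polynomial vectors of degree $<M$, where $M>\ord_\sigma D$ and $M\ge\ell\max\{4,\max_i\alpha_i\}$. The pullback of $\Ram$ has total degree $J=\varrho\cdot\nu$ on every disc near $\gamma$.

Let $\mu'$ be the contact vector with $D$ of the image of an arc with contact vector $\nu'$. Let $L'$ be the analytic subset of the lifting locus on which, at $t=0$, the contact vector with $D$ is at least $\mu'$ and each $\fb_j$ has order at least $\sum\nu'_i\ord_{E_i}\fb_j$. Then $0\in L'\subseteq S_x\times S_b'$, where $S_b'\subseteq S_b$ is a linear subspace of codimension $|\mu'|$.

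\emph{Step 1: a lower bound for $\dim L'$.} In local coordinates, write $\theta$ as $z_i=t^{\nu_i}u_i(t)$. Replace $t^{\nu_i}$ by $t^{\nu'_i}(t-t_i)^{\nu_i-\nu'_i}$, with distinct small $t_i\ne0$. After perturbing the $u_i$ and the remaining coordinates, we may assume that $g\ne0$ at each $t_i$ with $\nu_i'<\nu_i$. By Theorem \ref{T-smoothing}, the image in $V$ is smoothable at these points. Patch the local smoothings with the unchanged disc near the other zeros of $h$. Patching once more, now with respect to $\gamma$, gives points $s_k\to0$ of the lifting locus. Away from $t=0$, the discs $\gamma_{s_k}$ meet the image of $E$ only in $V_\reg\cap\{g\ne0\}$.

At $t=0$ their lifts to $Y$ still have contact vector $\nu'$. Indeed, write the $z_i$, and generators of an affine chart of $Y$ at $\theta(0)$, as quotients of functions on $V$, with a common denominator that does not vanish identically on $\gamma$. Its order at $0$ is bounded on discs near $\gamma$. Patching changes a disc only modulo $h^2$, and $h$ was chosen to vanish to high order.

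The substitution $z_i=t^{\nu'_i}u_i$ gives a chart for $\gamma_{s_k}$ at $0$ of order $\alpha\cdot\nu'+|\mu'|$. At the other points, local coordinates give charts whose orders add up to $J-\varrho\cdot\nu'$. By Lemma \ref{L-charts}, $L'$ has codimension at most $\lambda\cdot\nu'+J+|\mu'|$ in $S$ at each $s_k$, hence also at $0$. Its codimension in $S_x\times S_b'$ is thus at most $\lambda\cdot\nu'+J$. Consequently, $L'\cap(S_x\times0)$ has a component $\mathcal T$ through $0$ with
\begin{equation}\label{E-upper}
\operatorname{codim}(\mathcal T,S_x)\le\lambda\cdot\nu'+J.
\end{equation}

\emph{Step 2: a general member of $\mathcal T$.} Its lift $\theta''$ lies over $\sigma$. Let $\nu''$ be its contact vector at $0$, and let $\nu^p$ be those at the other points $p$ where it meets $E$. By Remark \ref{R-tangent}, the tangent vectors to $\mathcal T$ which fix these points $p$ lie in the image of $\theta''^*\Omega^\vee$. This image has total colength $\alpha\cdot\nu''+\sum_p\alpha\cdot\nu^p\le\ell\max\alpha_i\le M$, so it imposes that many independent conditions on $S_x$. Hence
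\[
\operatorname{codim}(\mathcal T,S_x)\ge\alpha\cdot\nu''+\sum_p(\alpha\cdot\nu^p-1).
\]
Since $\sigma(p)\notin D$, only components dominating $B$ occur in $\nu^p$. By \eqref{E-horizontal}, $\alpha\cdot\nu^p-1\ge\varrho\cdot\nu^p$. As $J=\varrho\cdot\nu''+\sum_p\varrho\cdot\nu^p$, the codimension is at least $\lambda\cdot\nu''+J$. Comparing with \eqref{E-upper} gives $\lambda\cdot\nu''\le\lambda\cdot\nu'$. The other inequalities hold because $\mathcal T\subseteq L'$.
\end{proof}

We can now treat ideals which have bounded degree in the variables $x$. Fix $q\in\R_{>0}^e$.

\begin{proposition}\label{P-bounded}
Fix a splitting $\pi=(y,x)$ with $s\ge1$, and an integer $k\ge1$. There is a constant $C$ with the following property. Let $\kappa\supseteq\kappa_0$, let $\bar y\in\C[[t]]^r$ have $c_\kappa(\bar y)<\infty$, and define $\kappa'$ from $\bar y$ as in \eqref{E-add}. Let $p\in\kappa'[[t]]^s$, and let $\fb_0,\ldots,\fb_e$ be ideals of $\kappa_0[X]\otimes_{\kappa_0[y]}\kappa'[[t]]$ containing $(x-p)^k$, where $y\mapsto\bar y$. Suppose that an arc $\gamma$ of $X$ over $\bar y$, a vector $m\in\N^e$ and $\beta\in\R$ satisfy
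\[
\ord_\gamma\fb_0\ge1,\qquad\ord_\gamma\fb_j\ge m_j\ \ (j\ge1),\qquad c_{\kappa'}(x\gamma)-\ord_\gamma\Ram-q\cdot m\le\beta.
\]
Then the same conditions hold for some $(\gamma',m')$ with $|m'|\le C(1+|\beta|+c_\kappa(\bar y))$.
\end{proposition}

\begin{proof}
Modulo $(x-p)^k$, the ring is generated as a $\kappa'[[t]]$-module by the products of fixed module generators of $\kappa_0[X]$ over $\kappa_0[y,x]$ with the monomials in $x-p$ of degree $<k$. Every submodule needs at most as many generators. So there are an affine space $\mathbf T$ over $\kappa_0$, a projection $\mathbf T\to\A^r$, and universal ideals on $X\times_{\A^r}\mathbf T$, such that every choice of $(\bar y,p,\fb_j)$ is induced by some $\tau\in\mathbf T(\kappa'[[t]])$.

By Noetherian induction, it suffices to find, for each closed subvariety $T\subseteq\mathbf T$ over $\kappa_0$, a dense open $T^\circ\subseteq T$ and a constant which works whenever the generic point of $\tau$ lies in $T^\circ$. Since $c_\kappa(\bar y)<\infty$, we may assume that $T$ dominates $\A^r$.

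For each component of $X\times_{\A^r}T$ dominating $\A^s\times T$, blow up the universal ideals and toroidalize the map to $T$, working over $\kappa_0$. We require $E$ to contain the zero loci of these ideals, the pullback of $\Ram$, and the locus where the map to $\A^s\times T$ is not \'etale. This gives finitely many diagrams to which Proposition \ref{P-lower} applies. In each of them, the $j$-th universal ideal becomes $\cO_Y(-\sum_ib_{ij}E_i)$.

Choose $T^\circ$ so that the maps $B\to T$ are isomorphisms over it. We also require that no fibre $\A^s$ over $T^\circ$ be contained in the closure of the image of the complement, in $X\times_{\A^r}T$, of the sets $Y\smallsetminus E$. As $c_{\kappa'}(x\gamma)<\infty$, the arc $(\gamma,\tau)$ then lifts to an arc $\theta$ in one of the $Y$, not contained in $E$, and $\sigma=f\theta$ is defined over $\kappa'$. Let $\nu$ be the contact vector of $\theta$; it is nonzero since $\ord_\gamma\fb_0\ge1$. Put $a_i=\lambda_i-\sum_{j\ge1}q_jb_{ij}$. Lemma \ref{L-generic}(i) gives $a\cdot\nu\le\beta$.

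Among the vectors $\nu'$ allowed in Proposition \ref{P-lower} which satisfy $a\cdot\nu'\le\beta$, choose a minimal one. If $g$ vanishes on $E_i$, then $\nu'_i\le\ord_tg(\bar y)\le\deg(g)c_\kappa(\bar y)$ by \eqref{E-izumi}. For the other indices, minimality shows that $\nu'_i>N$ is possible only if $a_i<0$ and $a\cdot\nu'>\beta-N|a_i|$. The $a_i$ are finitely many fixed numbers, so
\[
|\nu'|\le C'(1+|\beta|+c_\kappa(\bar y)),
\]
with $C'$ depending only on the diagram and on $q$.

Truncate $\theta$ at a high order in \'etale coordinates. This gives a holomorphic arc with contact vector $\nu$, lying over an arc congruent to $\sigma$ to high order. Apply Proposition \ref{P-lower} to it, and then Lemma \ref{L-generic}(ii) over $\kappa'$. We obtain an arc over $\sigma$ whose image $\gamma'$ in $X$ satisfies
\[
c_{\kappa'}(x\gamma')-\ord_{\gamma'}\Ram=\lambda\cdot\nu''\le\lambda\cdot\nu',\qquad\ord_{\gamma'}\fb_j\ge\sum_ib_{ij}\nu'_i.
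\]
For $j=0$ the last sum is positive, since $\nu'$ and $\nu$ have the same support. Take $m'_j=\sum_ib_{ij}\nu'_i$ for $j\ge1$.
\end{proof}

The following theorem removes the bound on the degree.

\begin{theorem}\label{T-key}
Let $X$ be a variety with canonical singularities and let $q\in\R_{>0}^e$. There is a constant $C$ with the following property. Let $I_0,\ldots,I_e$ be nonzero ideals on $X$ and let $\beta\in\R$. If some divisorial valuation $v$ with a centre on $X$ satisfies
\[
v(I_0)>0\qquad\text{and}\qquad A_X(v)-\sum_{j\ge1}q_jv(I_j)\le\beta,
\]
then there is such a valuation with $A_X(v)\le C(1+|\beta|)$.
\end{theorem}

\begin{proof}
Using a finite open cover, we may assume that $X$ is affine, with $\pi$ and $\kappa_0$ as above. Consider the pairs $(v,m)$, with $m\in\N^e$, such that
\[
v(I_0)>0,\qquad v(I_j)\ge m_j\ \ (j\geq1),\qquad A_X(v)-q\cdot m\le\beta,
\]
and choose one with $|m|$ minimal. It suffices to bound $|m|$ by a constant multiple of $1+|\beta|$.

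Take a field $\kappa$ over which $v$ and the $I_j$ are defined, and an arc $\gamma$ attached to $v$ by Remark \ref{R-valuations}. Let $t^{d_1},\ldots,t^{d_n}$, with $d_1\le\dots\le d_n$, be the elementary divisors of the module $\Lambda=T_\kappa(\pi\gamma)\subseteq\C[[t]]^n$. Put
\[
c_r=d_1+\dots+d_r,\qquad H_r=1+|\beta|+c_r.
\]
We prove by descending induction on $r$ that $|m|\le C_rH_r$, where $C_r$ depends only on $X$, $\pi$ and $q$. The case $r=0$ is the theorem.

If $m\ne0$, minimality gives $q\cdot m<A_X(v)-\beta+\max q_j$. Since $A_X(v)\le c_n$, this settles the case $r=n$. Suppose that $|m|\le C_{r+1}(H_r+d_{r+1})$. If $d_{r+1}\le H_r$, then $|m|\le2C_{r+1}H_r$. We may thus assume that $d_{r+1}>H_r$, so that
\[
|m|\le kd_{r+1},\qquad\text{where }k=\lceil2C_{r+1}\rceil.
\]

The least order of an $r\times r$ minor of a basis matrix of $\Lambda$ is $c_r$. Choose $r$ coordinates $y$ in which it is attained, and let $x$ be the others. Put $\bar y=y\gamma$ and define $\kappa'$ as in \eqref{E-add}. The projection of $\Lambda$ to the coordinates $y$ has colength $c_r$, that is, $c_\kappa(\bar y)=c_r$. Its kernel $T_{\kappa'}(x\gamma)$ is contained in $t^{d_{r+1}}\C[[t]]^{n-r}$, since otherwise some $r+1$ vectors of $\Lambda$ would have a minor of order less than $c_{r+1}$. The coefficients of $x\gamma$ in degrees $<d_{r+1}$ are therefore killed by $\Der_{\kappa'}(\C)$, so they belong to $\kappa'$. Thus $x\gamma\equiv p\bmod t^{d_{r+1}}$ for some $p\in\kappa'[t]^{n-r}$.

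Set $\fb_j=I_j+(x-p)^k$ for $0\le j\le e$. Then $\ord_\gamma\fb_0\ge1$ and $\ord_\gamma\fb_j\ge m_j$ for $j\geq1$. By \eqref{E-add},
\[
c_{\kappa'}(x\gamma)-\ord_\gamma\Ram-q\cdot m=A_X(v)-c_r-q\cdot m\le\beta-c_r.
\]
Proposition \ref{P-bounded} gives $(\gamma',m')$ satisfying the same inequalities, with $|m'|\le C'H_r$. Since there are finitely many splittings, $C'$ depends only on $X$, $\pi$, $q$ and $k$.

We have $I_j\subseteq\fb_j$, and \eqref{E-add} gives $c_\kappa(\pi\gamma')-\ord_{\gamma'}\Ram-q\cdot m'\le\beta$. By Remark \ref{R-valuations}, $\gamma'$ yields a valuation $v'$ such that $(v',m')$ is one of the pairs considered at the start. Minimality now gives $|m|\le|m'|\le C'H_r$.
\end{proof}

We deduce the main result.

\begin{corollary}\label{C-main}
Let $(X,\Delta)$ be a log canonical pair and let $q\in\R^e_{>0}$. There are a finite set $\Sigma\subset\R$ and an integer $N$ such that the following holds for every nonempty closed $Z\subsetneq X$ and all nonzero ideals $I_1,\ldots,I_e$.
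\begin{enumerate}[(i)]
\item If $J_j\equiv I_j\bmod I_Z^N$ are nonzero ideals, then $\mld_Z(X,\Delta,I^q)=\mld_Z(X,\Delta,J^q)$.
\item Some divisor $E$ with $A_{X,\Delta}(E)\in\Sigma$ computes $\mld_Z(X,\Delta,I^q)$.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume that $X$ is affine. Take a $\Q$-factorial dlt modification \cite[Theorem 3.1]{KK}, followed by a $\Q$-factorial terminalization of the underlying klt variety \cite[Corollary 1.4.3]{BCHM}. This gives a crepant model $(X',\Delta')$ with $X'$ terminal and $\Q$-factorial, and with $\Delta'\ge0$. Write $\Delta'=\sum\delta_lD_l$, with $\delta_l>0$ and $D_l$ effective Cartier divisors. Then
\[
A_{X,\Delta}(v)=A_{X'}(v)-\sum\delta_lv(D_l).
\]
Blowing up closed points of a fixed log resolution shows that every closed point of $X$ is the centre of a divisor with $A_{X,\Delta}\le\beta_0$, where $\beta_0$ is a constant. In particular, $\mld_Z(X,\Delta,I^q)\le\beta_0$.

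Apply Theorem \ref{T-key} on $X'$ to $I_0=I_Z\cO_{X'}$ and to the ideals $I_j\cO_{X'}$ and $\cO(-D_l)$, with exponents $q_j$ and $\delta_l$. Take $\beta$ to be the minimal log discrepancy if it is finite, and $\beta=-1$ otherwise. The divisor $E$ underlying the resulting valuation computes $\mld_Z(X,\Delta,I^q)$, and $A_{X'}(E)\le C_1$ for a constant $C_1$. Since $K_{X'}$ is $\Q$-Cartier, $A_{X'}(E)$ lies in a finite set. So do the integers $\ord_ED_l$, because $A_{X,\Delta}(E)\ge0$. This proves (ii).

Choose $N>C_1/\min q_j$. For $J_j$ as in (i) we have $\ord_EJ_j\ge\min\{\ord_EI_j,N\}$. If some $\ord_EI_j$ is at least $N$, then $\mld_Z(X,\Delta,J^q)=-\infty$. Otherwise $\ord_EJ_j\ge\ord_EI_j$ for all $j$. In both cases $\mld_Z(X,\Delta,J^q)\le\mld_Z(X,\Delta,I^q)$. As $N$ does not depend on the ideals, the opposite inequality follows by symmetry.
\end{proof}

\section{Applications and examples}\label{S-appl}

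A set of real numbers satisfies the ACC (respectively, the DCC) if it contains no infinite strictly increasing (respectively, decreasing) sequence. The passage from boundedness to the ACC goes back to \cite{MN}. We include the short argument, since our ambient pair is only log canonical.

\begin{corollary}\label{C-acc}
Let $(X,\Delta)$ be a log canonical pair and let $\Gamma\subset\R_{>0}$ satisfy the DCC. The set of all finite values $\mld_x(X,\Delta,I_1^{q_1}\cdots I_e^{q_e})$, where $x\in X$ is a closed point, $e\in\N$, the $I_j$ are nonzero ideals and $q_j\in\Gamma$, satisfies the ACC.
\end{corollary}

\begin{proof}
Suppose that $\mu_i=\mld_{x_i}(X,\Delta,\prod_jI_{ij}^{q_{ij}})\ge0$ is strictly increasing. Discard the factors which are trivial at $x_i$. Then $\sum_jq_{ij}\le\beta_0$, with $\beta_0$ as in the previous proof. Passing to a subsequence, we may assume that the number of factors is constant and that each sequence $(q_{ij})_i$ is nondecreasing, with limit $q_j$.

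Let $E_i$ compute $\mld_{x_i}(X,\Delta,\prod_jI_{ij}^{q_j})$, with $A_{X,\Delta}(E_i)\in\Sigma$. Since $\mu_i\ge0$, the integers $\ord_{E_i}I_{ij}$ are bounded. We may thus assume that $A=A_{X,\Delta}(E_i)$ and $m_j=\ord_{E_i}I_{ij}$ do not depend on $i$. Then $0\le\mu_i\le A-\sum q_{ij}m_j$, and the right side tends to $\mu=A-\sum q_jm_j$. Hence $\mu\ge0$, and so $\mu=\mld_{x_i}(X,\Delta,\prod_jI_{ij}^{q_j})\le\mu_i$. The sequence $\mu_i$ therefore converges to $\mu$ from above, a contradiction.
\end{proof}

By the equivalences of \cite[Theorem 4.6]{Ka3}, we also obtain the ACC for $a$-lc thresholds on every fixed klt germ.

\begin{corollary}
Let $x\in X$ be a klt germ, let $a\ge0$, and let $\Gamma\subset\R_{>0}$ satisfy the DCC. The set of $t\ge0$ such that $\mld_x(X,\mathfrak a\fb^t)=a$, where $\mathfrak a$ and $\fb$ are formal products of ideals with exponents in $\Gamma$ and $\fb$ is nontrivial at $x$, satisfies the ACC.
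\end{corollary}

We end with three examples. The first shows that the main result applies when other invariants change, and the other two show that its hypotheses are needed.

\begin{example}
In $\C[x,y,z]$, let $I=(x^2,y)$ and $I_N=(x^2,xy,y-z^N)$. As observed in \cite{Dua}, these ideals have different Hilbert functions and different Betti numbers at the origin for every large $N$. By Corollary \ref{C-main}, for each $q>0$ we nevertheless have $\mld_0(\A^3,I^q)=\mld_0(\A^3,I_N^q)$ for $N\gg0$.
\end{example}

\begin{example}
The integer $N$ must depend on $q$. For $N\geq 2$, the ideals $I=(x^2)$ and $J=(x^2+y^N)$ of $\C[x,y]$ agree modulo $(x,y)^N$, and their log canonical thresholds are $1/2$ and $1/2+1/N$. For $q=1/2+1/N$ we have $\mld_0(\A^2,I^q)=-\infty$ and $\mld_0(\A^2,J^q)=0$.
\end{example}

\begin{example}
The boundary must be effective. On $\A^2$, let $\Delta=-\{x=0\}$, $I=(x^2)$ and $J=((x-y^N)^2)$. Then $I\equiv J\bmod(x,y)^N$, but $\mld_0(\A^2,\Delta,I)=1$ and $\mld_0(\A^2,\Delta,J)=-\infty$ for every $N\geq1$.
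\end{example}

\end{document}
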